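\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assu}{Assumption}
\newtheorem{ex}{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\un}{\mathbf 1}

\title{Self-organized criticality of integrate-and-fire networks\\ in the diffusive scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ integrate-and-fire neurons with a hard threshold. Each spike gives the other neurons centred random kicks of order $N^{-1/2}$, a part of which is shared. For neurons spiking at a bounded rate, this scaling is known to produce a conditional McKean--Vlasov limit with a continuous common noise. We prove that with a hard threshold the network becomes critical by itself, however weak the coupling. Almost all spikes belong to avalanches involving a positive fraction of the network, and the avalanche sizes obey a universal law. As $N\to\infty$ and then $\eps\to0$, the number of spikes per neuron emitted before time $T$ in avalanches of at most $\eps N$ neurons is equivalent to $\pi\sigma^2T/(\xi^2\log(1/\eps))$. Here $\sigma^2$ is the variance of the intrinsic noise and $\xi^2$ that of the shared part of a kick. We also identify the equation solved by the mean field limit points. Their spike count is a pure jump process with dense jumps, so that they have no firing rate.
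\end{abstract}

\section{Introduction}

When the interactions between $N$ particles are centred and of order $N^{-1/2}$, the central limit theorem turns them into a noise, part of which is common to all particles. For spiking neurons, this \emph{diffusive scaling} expresses a balance between excitation and inhibition, in the spirit of \citet{vVS}. Its mean field limit was found by \citet{ELL21,ELL22}. In Example~3 of the second paper, neurons spike at a rate $f$, a spike of neuron $k$ moves neuron $i$ by $N^{-1/2}\Psi(u^k,u^i)$, and the limit has the form
\begin{equation}\label{eq:soft}
d\bar X^i_T=b\,dT+\sigma\,d\beta^i_T+\kappa\sqrt{r_T}\,dW^i_T+\xi\sqrt{r_T}\,dW_T .
\end{equation}
The firing rate $r_T$ is the conditional mean of $f$ given the common noise $W$. Rates of convergence for such models are given in \citet{ELL23} and \citet{BL}. In all these works the spiking mechanism is regular, and $r_T$ is finite by construction.

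The standard neuron model is not of this type. An \emph{integrate-and-fire} neuron spikes when its potential reaches a threshold, so that one spike can trigger others at once. This paper studies the diffusive scaling for that model.

Let $X^{N,i}$ be the distance of neuron $i$ to the threshold. Between spikes, the active neurons follow
\begin{equation}\label{eq:XN}
dX^{N,i}_T=b(X^{N,i}_T)\,dT+\sigma\,d\beta^i_T,\qquad 1\le i\le N,
\end{equation}
with independent Brownian motions $\beta^i$. When one of them reaches $0$ it spikes: it becomes inactive and its spike is put in a queue. The following operation is then repeated until the queue is empty.
\begin{quote}
Remove one spike from the queue and draw fresh i.i.d.\ marks $u^0,u^1,\dots,u^N$. Add $N^{-1/2}\Psi(u^0,u^i)$ to each active $X^{N,i}$. The neurons which now lie in $(-\infty,0]$ spike in their turn.
\end{quote}
The whole sequence takes no time and is called an \emph{avalanche}. Its size is its number of spikes. A neuron which has spiked stays inactive for a refractory period $\delta>0$ and then restarts from $1$. Put
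\[
\mathcal S_N(\eps,T)=\frac1N\,\#\{\text{spikes in $[0,T]$ that belong to avalanches of size at most }\eps N\}.
\]
Our main result, Theorem \ref{thm:main}, states that as $N\to\infty$ and then $\eps\to0$,
\begin{equation}\label{eq:law}
\mathcal S_N(\eps,T)\sim\frac{\pi\sigma^2}{\xi^2}\,\frac{T}{\log(1/\eps)} .
\end{equation}
Since the right side tends to zero, almost all spikes occur in macroscopic avalanches, and \eqref{eq:soft} has no analogue with a finite rate $r_T$. Since it does so only logarithmically, avalanches of all sizes occur: the number of those larger than $\eps N$ is $\eps^{-1+o(1)}$. No parameter has to be tuned. The constant in \eqref{eq:law} does not depend on the drift, the refractory period, the initial law or the mean activity.

Scale-free avalanches were recorded in cortical tissue by \citet{BP}, and their origin has been debated since. One proposal is self-organized criticality \citep{BTW}, for instance through adaptive synapses \citep{LHG}. Another is the balance of excitation and inhibition \citep{Ben}. Formula \eqref{eq:law} proves, for one model, that balance and a threshold suffice. We do not claim that its exponent fits the recordings.

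The rigorous theory of threshold networks mostly concerns weights of order $1/N$. There, a macroscopic avalanche appears as a blow-up of the limit equation, and it can be avoided for weak coupling and suitable initial data; see \citet{CCP} and \citet{DIRTa,DIRTb}. An exogenous common noise is added in \citet{LS} and \citet{HPRS}. A diffusion coefficient depending on the firing rate, but no common noise, appears in \citet{DZ} and \citet{TW}. For a prescribed boundary of H\"older exponent $1/2$, first passage laws can be singular \citep{KW}, and \citet{TM} pointed out the relevance of this for neural coding. We know of no earlier treatment of a hard threshold when the common noise is produced by the spikes themselves.

Here is a heuristic explanation of \eqref{eq:law}, for $\sigma=1$. If the firing rate is $Z$, the density near the threshold is about $2Zx$. A burst of $\ell N$ spikes shifts all neurons by about $\xi\sqrt\ell$, which pushes a mass of order $Z\xi^2\ell$ over the threshold. The response is thus proportional to the cause at every scale. Let $Z_j$ be the rate seen at the time resolution $e^{-j}$. As long as it is small, it evolves in $j$ according to
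\[
dZ_j=\xi\sqrt{2/\pi}\;Z_j^{3/2}\,dw_j ,
\]
where $w$ is a Brownian motion. The solution is the inverse of a squared Bessel process of dimension four. It is a strict local martingale, with mean equivalent to $\pi/(\xi^2j)$. The mass which it loses is carried by the avalanches larger than $e^{-j}N$.

The proof has two parts. A multiscale inequality, valid also where the activity is large, gives the order of magnitude in \eqref{eq:law}. A blow-up analysis at typical times then justifies the equation for $Z_j$ and gives the constant. Three ideas are borrowed. Stretching time so that avalanches have a positive duration comes from \citet{DZ} and \citet{TW}. Summing deviations from linearity over dyadic scales goes back to \citet{Jones}. A diffusion indexed by the logarithm of the scale describes the two-dimensional stochastic heat equation in \citet{DG}.

{\bf Organization of the paper.} Section \ref{sec:2} contains the assumptions, the limit equation and the results. The mean field limit is obtained in Section \ref{sec:3}, and the law of the avalanches in Section \ref{sec:4}. Two pathwise estimates are proved in the Appendix.

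{\bf General notation.} We write $\rho(g)=\int g\,d\rho$. Primes denote space derivatives. A nondecreasing process is identified with its Stieltjes measure, and is extended by $0$ to negative times. The constants $c,C>0$ depend only on the parameters of the model, and on the time horizon when there is one. We put $K=\|b\|_\infty$ and
\[
q_r(x)=x(2\pi r^3)^{-1/2}e^{-x^2/2r}.
\]

\section{Assumptions and main results}\label{sec:2}

\subsection{Assumptions}

\begin{assu}\label{ass:1}
The drift $b$ is bounded and Lipschitz, and $\sigma,\delta>0$. All neurons are active at time $0$, and their positions are i.i.d.\ with a law $\nu_0$ on $(0,\infty)$.
\end{assu}

Let $\nu$ be the law of a mark and put
\[
\tilde\Psi(u)=\int\Psi(u,v)\,\nu(dv),\qquad \xi^2=\int\tilde\Psi^2\,d\nu,\qquad \kappa^2=\iint\Psi^2\,d\nu\,d\nu-\xi^2 .
\]

\begin{assu}\label{ass:2}
The function $\Psi$ is bounded and measurable, $\int\tilde\Psi\,d\nu=0$, $\xi>0$ and $\kappa>0$.
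\end{assu}

The centring and the condition $\kappa>0$ are also imposed in \citet{ELL22}. The condition $\xi>0$ says that a common noise is present.

\begin{ex}
Each spike is excitatory or inhibitory with probability $1/2$. It reaches each neuron independently with probability $p\in(0,1)$, and then moves it by $J/\sqrt N$. Here $\xi^2=J^2p^2$ and $\kappa^2=J^2p(1-p)$, and any $J>0$ is allowed.
\end{ex}

\subsection{Main results}

Assumptions \ref{ass:1} and \ref{ass:2} are in force throughout.

\begin{thm}\label{thm:main}
For all $T,\eta>0$,
\[
\lim_{\eps\to0}\ \limsup_{N\to\infty}\ \PP\Big(\Big|\log(1/\eps)\,\mathcal S_N(\eps,T)-\frac{\pi\sigma^2}{\xi^2}\,T\Big|>\eta\Big)=0 .
\]
\end{thm}

\begin{cor}\label{cor:zipf}
Let $T>0$ and $\eta\in(0,1)$. With probability tending to one as $N\to\infty$ and then $\eps\to0$, the avalanches of size larger than $\eps N$ contain a fraction at least $1-\eta$ of the spikes of $[0,T]$, and their number lies between $\eps^{-1+\eta}$ and $(1+T/\delta)\eps^{-1}$.
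\end{cor}

A linear change of time reduces everything to $\sigma=1$, which we assume from now on.

To describe the mean field limit we stretch the avalanches. Let each transmission of a spike take an independent exponential time of mean $\kappa^2/N$, during which physical time is frozen. We write $t$ for this \emph{stretched time}. Let $\alpha^N_t$ be the indicator that the queue is not empty, and $A^N_t=\int_0^t\alpha^N_sds$. Physical time is then $\theta^N_t=t-A^N_t$.

Give each neuron and each spike the mass $\kappa^2/N$. Let $\rho^N_t$ be the distribution of the mass of the active neurons. Let $\Lambda^N_t$, $L^N_t$ and $R^N_t$ be the masses of the emitted spikes, of the transmitted spikes and of the restarts. Finally, let $B^N_t$ be the sum of $N^{-1/2}\tilde\Psi(u^0)$ over the past transmissions, and put
\[
a=\xi^2/\kappa^2 .
\]

\begin{defi}\label{def:sol}
A \emph{solution} is a family $(\rho,\Lambda,R,A,B)$ of c\`adl\`ag processes, adapted to a filtration $(\F_t)$ satisfying the usual conditions, with the following properties.
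\begin{description}
\item[i)] $A_t=\int_0^t\alpha_sds$ with $0\le\alpha\le1$, and $B$ is a continuous martingale with $B_0=0$ and $\langle B\rangle=aA$.
\item[ii)] $\Lambda$ is continuous and nondecreasing, with $\Lambda_0=0$. The queue $Q=\Lambda-A$ is nonnegative, and $\alpha=1$ a.e.\ on $\{Q>0\}$.
\item[iii)] $R$ is nondecreasing, with $R_0=0$. Setting $\theta_t=t-A_t$, we have $\Lambda_s\le R_t$ if $\theta_s<\theta_t-\delta$, and $R_t\le\Lambda_s$ if $\theta_s>\theta_t-\delta$.
\item[iv)] $\rho_t$ is a finite measure on $[0,\infty)$ and $\rho_0=\kappa^2\nu_0$. Its image $\tilde\rho_t$ under $x\mapsto x-B_t$ satisfies, almost surely, for all $g\in C^{1,2}_b$,
\begin{equation}\label{eq:pde}
d\tilde\rho_t(g)=\tilde\rho_t\big(\partial_tg+\tfrac12g''+(1-\alpha_t)b(\cdot+B_t)g'\big)dt-g(t,-B_t)\,d\Lambda_t+g(t,1-B_t)\,dR_t .
\end{equation}
\end{description}
\end{defi}

Since \eqref{eq:pde} holds path by path, its test functions may depend on the whole trajectory. It\^o's formula gives, for deterministic smooth $g$ with bounded derivatives,
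\begin{equation}\label{eq:spde}
d\rho_t(g)=\rho_t\big(\partial_tg+\tfrac12(1+a\alpha_t)g''+(1-\alpha_t)bg'\big)dt+\rho_t(g')\,dB_t-g(t,0)\,d\Lambda_t+g(t,1)\,dR_t .
\end{equation}
This stochastic Fokker--Planck equation replaces \eqref{eq:soft}. Taking $g=1$ gives $\rho_t(1)=\kappa^2-\Lambda_t+R_t\le\kappa^2$. By iii), $\Lambda$ and $R$ therefore increase by at most $\kappa^2$ while $\theta$ increases by less than $\delta$. In particular $\theta_t\to\infty$, uniformly over all solutions.

\begin{thm}\label{thm:limit}
The sequence $(\rho^N,\Lambda^N,R^N,A^N,B^N)$ is tight, and each of its limit points is a solution. The convergence is locally uniform for $\Lambda^N,A^N,B^N$. For $R^N$ and $\rho^N$ it holds locally in Lebesgue measure, with the vague topology on measures.
\end{thm}

The number of spikes per neuron of a solution, up to physical time $T$, is
\[
\mathcal N_T=\kappa^{-2}A_{\sup\{t\,:\,\theta_t\le T\}} .
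\]

\begin{thm}\label{thm:jumps}
For every solution, $\mathcal N$ is almost surely the sum of its jumps, and the jump times are dense. For every $T>0$,
\[
\log(1/\eps)\sum_{T'\le T}\Delta\mathcal N_{T'}\,\un_{\{\Delta\mathcal N_{T'}<\eps\}}\longrightarrow\frac{\pi T}{\xi^2}\qquad(\eps\to0)
\]
in probability, uniformly over all solutions.
\end{thm}

\begin{rem}
We do not prove that solutions are unique in law. Theorem \ref{thm:main} holds nevertheless along the whole sequence $N\to\infty$, because our estimates are uniform over all solutions.
\end{rem}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:3}

{\it Step 1. Tightness and the equation.} The processes $L^N-A^N$ and $B^N$ are martingales with brackets $\kappa^2A^N/N$ and $aA^N$, and with jumps $O(N^{-1/2})$. As $A^N$ is $1$-Lipschitz, $(A^N,B^N)$ is $C$-tight and $L^N-A^N\to0$ locally uniformly in probability. Moreover $R^N_t\le\Lambda^N_t\le\kappa^2(1+t/\delta)$.

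Let $g$ be smooth with compact support. In the frame moving with $B^N$, a transmission moves neuron $i$ by $N^{-1/2}(\Psi(u^0,u^i)-\tilde\Psi(u^0))$. These displacements have variance $\kappa^2/N$ and occur at rate $N/\kappa^2$. During an avalanche, the generator acting on $g$ is therefore $\frac12g''+O(N^{-1/2})$. Outside avalanches it is $\frac12g''+b(\cdot+B^N)g'$.

Given $u^0$, the displacements are independent and centred. Leaving aside the removal of the spiking neurons, a transmission thus changes $\tilde\rho^N(g)$ by a quantity with second moment $O(N^{-2})$. The martingale part of $\tilde\rho^N(g)$, including the Brownian terms, has bracket $O(1/N)$. Finally, a neuron is removed within distance $O(N^{-1/2})$ of the threshold. Hence the $N$-neuron system satisfies \eqref{eq:pde} up to an error which vanishes in probability, locally uniformly in time.

Up to this error, $\tilde\rho^N(g)$ has variation bounded uniformly in $N$. Helly's theorem gives the tightness of $(\rho^N,\Lambda^N,R^N)$ for local convergence in measure. Take a subsequence which converges almost surely, by Skorokhod's representation. All terms of \eqref{eq:pde} converge. For the drift term, note that $\alpha^N$ converges weakly in $L^2_{loc}$ while the other factor converges strongly. The limit has a c\`adl\`ag version which satisfies \eqref{eq:pde}, with $\rho_{0-}=\kappa^2\nu_0$. A cut-off extends the equation to $g\in C^{1,2}_b$.

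{\it Step 2. Continuity of $\Lambda$.} By \eqref{eq:pde} and the positivity of $\rho_t$, we have $\Delta\Lambda_t\le\rho_{t-}(\{0\})$. This vanishes for $t=0$. For $t>0$, choose $h\in(0,t)$ such that $|B_s-B_t|\le1/2$ on $[t-h,t]$. Apply \eqref{eq:pde} on $[t-h,t)$ to $g(s,y)=p_{t-s+\eta}(y+B_t)$, where $p$ is the heat kernel. Dropping the term in $\Lambda$ and using $\|p_v'\|_\infty\le C/v$, we get
\[
(2\pi\eta)^{-1/2}\rho_{t-}(\{0\})\le C\big(h^{-1/2}+\log(1/\eta)\big).
\]
Letting $\eta\to0$ shows that $\Lambda$ is continuous.

{\it Step 3.} The monotone functions $\Lambda^N$ now converge locally uniformly, and so do the queues $Q^N=\Lambda^N-L^N$. Since $\alpha^N=\un_{\{Q^N>0\}}$, property ii) follows. The inequalities in iii) hold for each $N$ and pass to the limit. The martingales $B^N$ and $(B^N)^2-aA^N$ are bounded in $L^2$ at fixed times. This gives i), in the filtration generated by the limit. \qed

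\section{Proof of Theorems \ref{thm:main} and \ref{thm:jumps}}\label{sec:4}

We consider a solution, and \emph{all estimates and limits below are uniform over solutions}. An \emph{excursion} is a connected component of $\{Q>0\}$. Since $Q$ decreases at speed at most one, an excursion on which $Q$ exceeds $x$ has length at least $x$.

We introduce two measures $A_\eps\le A^\eps\le A$. The measure $A^\eps$ is obtained by removing from $A$ the excursions longer than $\eps$. The measure $A_\eps$ is obtained by removing the intervals of length at least $\eps$ on which $\theta$ is constant. The restrictions of both to $[0,t]$ are $\F_{t+\eps}$-measurable.

\subsection{Fluctuations at a single scale}

The first lemma says that an activity $z$ cannot be predicted with a precision better than $z^{3/2}$, unless a large avalanche occurs.

\begin{lem}\label{lem:one}
There are $c_0,c_1>0$ with the following property. Let $z\in(0,1]$, $r\le c_0z^2$, $t\ge0$, $I_-=[t-r,t]$, $I_+=[t,t+r]$ and $\eta=1/200$. Let $\mathcal E$ be the event that
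\begin{description}
\item[a)] $|\Lambda(I_+)-\Lambda(I_-)|\le\eta z^{3/2}r$,
\item[b)] each half of $I_+$ has $\Lambda$-measure at least $zr/4$,
\item[c)] $Q\le zr/8$ on $I_+$.
\end{description}
Then $\PP(\mathcal E\mid\F_t)\le1-c_1$ on $\{zr\le\Lambda(I_-)\le2zr\}$.
\end{lem}

\begin{proof}
{\it Step 1. Two scenarios.} Put $w_v=B_t-B_{t+v}$ and $\ell=\sqrt{zr}$. By the Dambis--Dubins--Schwarz theorem, $w_v=W(A_{t+v}-A_t)$, where $W$ is a Brownian motion of variance $a$ independent of $\F_t$, possibly on an extension of the space. Define
\begin{align*}
E_+&=\{W\ge-\eta\ell\text{ on }[0,4zr],\ \ W\ge\ell\text{ on }[zr/8,4zr]\},\\
E_-&=\{-\ell\le W\le\eta\ell\text{ on }[0,4zr],\ \ W\le0\text{ on }[zr/8,4zr]\}.
\end{align*}
By scaling, both events have probability at least some $c_1>0$ depending only on $a$. On $\mathcal E$ we have $\Lambda(I_+)\le3zr$. Since $A=\Lambda-Q$, we also have $A([t,t+r/2])\ge zr/8$ and $A(I_+)\le4zr$. So the bounds imposed on $W$ over $[0,4zr]$ hold for $w$ over $[0,r]$, and those imposed over $[zr/8,4zr]$ hold for $w$ over $[r/2,r]$.

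{\it Step 2. Comparison.} Use \eqref{eq:pde} in the coordinate $y=x+w_v$, in which the threshold is at $w_v$. Let $h(v,y)=\operatorname{erfc}(y/\sqrt{2v})$ and
\[
g^\pm(v,y)=h\big(r-v,\,y\mp K(r-v)\big),\qquad H^\pm=\rho_t\big(g^\pm(0,\cdot)\big).
\]
The variables $H^\pm$ are $\F_t$-measurable. As $h$ solves the heat equation and $h'<0$, the $dt$ term in \eqref{eq:pde} is nonpositive for $g^+$ and nonnegative for $g^-$. We integrate up to $v<r$ and let $v\uparrow r$.

On $\mathcal E\cap E_+$, the terminal term for $g^-$ vanishes, because the mass then lies in $\{y\ge\ell\}$. Moreover $g^-(v,w_v)\le1+2\eta\sqrt z$ for $v\le r/2$, and $g^-(v,w_v)\le h(r,\ell)\le1-\sqrt z/2$ for $v\ge r/2$. By b) and then a),
\begin{equation}\label{eq:plus}
H^-\le\Lambda(I_+)+(6\eta-\tfrac18)z^{3/2}r\le\Lambda(I_-)+(7\eta-\tfrac18)z^{3/2}r .
\end{equation}
On $\mathcal E\cap E_-$, we have $g^+(v,w_v)\ge1-2\eta\sqrt z$ for all $v<r$. The terminal term is nonnegative, and the term in $R$ is at most $Ce^{-c/r}$. Hence
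\begin{equation}\label{eq:minus}
H^+\ge\Lambda(I_-)-7\eta z^{3/2}r-Ce^{-c/r}.
\end{equation}

{\it Step 3.} For $0\le x\le r^{1/4}$ we have $g^+(0,x)\le(1+Cr^{1/4})g^-(0,x)$. For larger $x$ we have $g^+(0,x)\le Ce^{-c/\sqrt r}$. So \eqref{eq:plus}, which implies $H^-\le2zr$, gives
\[
H^+-H^-\le Cr^{1/4}zr+Ce^{-c/\sqrt r}.
\]
But \eqref{eq:plus} and \eqref{eq:minus} together give $H^+-H^-\ge z^{3/2}r/20-Ce^{-c/r}$. If $c_0$ is small, they are therefore incompatible. The outer inequalities in \eqref{eq:plus} and \eqref{eq:minus} involve only $\F_t$-measurable variables. Thus, given $\F_t$, the event $\mathcal E$ is disjoint from $E_+$ or from $E_-$.
\end{proof}

\subsection{Small avalanches are rare}

Let $\mathcal H(t,r,z)$ be the event that $Q$ has a zero in $[t-r,t]$ and that $\Lambda([t-r,t])\ge zr$. We bound the number of scales at which it occurs.

\begin{lem}\label{lem:green}
Let $J=[t_0,t_0+\ell]$ with $t_0\ge0$ and $\ell\le1$, and let $z\in(0,1]$. Summing over the scales $r=2^{-i}\ell\le c_0z^2/4$, $i\ge1$, we have
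\[
\sum_r\int_J\PP\big(\mathcal H(t,r,z)\mid\F_{t_0}\big)\,dt\le C\ell/z .
\]
\end{lem}

\begin{proof}
Fix an interval $J_0$ of length $\ell$. Consider its dyadic subintervals $I=I_-\cup I_+$, with halves of length $r$, and put $s_I=\Lambda(I)/|I|$. Call $I$ a \emph{candidate} if $I_-$ contains a zero of $Q$ and $s_{I_-}\in[z,2z]$.

{\it Step 1.} We claim that, on every path, the candidates for which a), b) or c) fails have total length at most $C\ell/z$.

Let $F(x)=xz/(x+z)$ and $\gamma_I=F(s_I)-\frac12F(s_{I_-})-\frac12F(s_{I_+})$. As $F$ is concave with values in $[0,z]$, we have $\gamma_I\ge0$, and by telescoping $\sum_I|I|\gamma_I\le z\ell$. We have $F''\le-c/z$ on $[0,6z]$, and $\gamma_I$ increases when $s_{I_+}$ moves away from $s_{I_-}$. So if a) fails, then $\gamma_I\ge cz^2$. If a) holds and b) fails, then $\gamma_{I_+}\ge cz$. The candidates of these two kinds have total length at most $C\ell/z$.

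If c) fails, then $I$ meets an excursion of length $S\ge z|I|/16$. As $I$ contains a zero of $Q$, it contains an endpoint of this excursion. For a given excursion, such intervals have total length at most $C\min(S/z,\ell)$. All excursions meeting $J_0$, except at most two, are contained in $J_0$. Summing over them proves the claim.

{\it Step 2.} Being a candidate is determined at the midpoint of $I$. By Lemma \ref{lem:one} and Step 1, the candidates with midpoint in $J$ and $r\le c_0z^2$ have a total length whose conditional expectation given $\F_{t_0}$ is at most $C\ell/(c_1z)$. If $I_-$ contains a zero of $Q$ and $s_{I_-}>2$, then $Q>r$ at the midpoint. Such intervals have total length at most $C\ell$, by the last argument of Step 1.

Round $z$ down to a power of two and sum over the bands $[z,2z],[2z,4z],\dots,[1,2]$ and $(2,\infty)$. Apply the resulting bound to $J_0=J+\phi$ and $J_0=J+\phi-\ell$, and average over $\phi\in[0,\ell]$. The sum over the midpoints becomes the integral over $J$.
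\end{proof}

\begin{prop}\label{prop:upper}
For $J=[t_0,t_0+\ell]$ with $\ell\le1$, and $\eps\le\ell/2$,
\[
\E\big[A^\eps(J)^2\mid\F_{t_0}\big]^{1/2}\le\frac{C\ell}{\log(\ell/\eps)} .
\]
\end{prop}

\begin{proof}
Let $S(n)\le1$ be the best constant such that $\E[A^{2^{-n}\ell}(J)\mid\F_{t_0}]\le S(n)\ell$ for all such $J$. It is nonincreasing in $n$. For $\eps\le2^{-n}\ell$,
\[
A^\eps(J)^2\le2\int_J\big(\eps+A^\eps([t+\eps,t+\eps+\ell])\big)A^\eps(dt).
\]
Conditioning the integrand on $\F_{t+\eps}$ gives
\begin{equation}\label{eq:second}
\E[A^\eps(J)^2\mid\F_{t_0}]\le2\big(S(n)+2^{-n}\big)^2\ell^2 .
\end{equation}
It is thus enough to show that $S(n)\le C/n$.

Let $\eps=2^{-2n}\ell$ and $z=M/n$, where $M$ is fixed below and $n$ is large. By Lemma \ref{lem:green}, there is an $\F_{t_0}$-measurable choice of $r=2^{-i}\ell$, with $n/2\le i\le n$, such that
\[
\int_J\PP(\mathcal H(t,r,z)\mid\F_{t_0})\,dt\le C\ell/M .
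\]
Outside $\mathcal H(t,r,z)$ we have $A^\eps([t-r,t])\le zr+\eps$. Indeed, if $Q$ has no zero in $[t-r,t]$, the left side vanishes. Otherwise let $t'$ be the first zero. Then $A^\eps([t-r,t'])\le\eps$ and $A([t',t])\le\Lambda([t',t])<zr$. Now write
\[
A^\eps(J)\le2r+\int_{t_0+r}^{t_0+\ell}r^{-1}A^\eps([t-r,t])\,dt .
\]
On $\mathcal H(t,r,z)$, use the Cauchy--Schwarz inequality and \eqref{eq:second} for the interval $[t-r,t]$. This is allowed because $\eps\le2^{-n}r$. We obtain
\[
S(2n)\le C2^{-n/2}+M/n+CM^{-1/2}\big(S(n)+2^{-n}\big).
\]
Choose $M$ with $CM^{-1/2}\le1/4$. Then $2nS(2n)\le C+\frac12nS(n)$ for large $n$, so $nS(n)$ is bounded.
\end{proof}

Letting $\eps\to0$ shows that
\begin{equation}\label{eq:alpha}
\alpha=\un_{\{Q>0\}}\quad\text{a.e.},\qquad d\theta_t=\un_{\{Q_t=0\}}dt .
\end{equation}
From now on we fix a horizon $t_*$. Let $S$ run over the lengths of the excursions meeting $[0,t_*]$. Separating those with $S\le\sqrt h$ from the others, we get
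\begin{equation}\label{eq:sum}
\E\sum_S\min(S,h)\le\frac C{\log(1/h)}+C\sqrt h\longrightarrow0\qquad(h\to0).
\end{equation}

\subsection{Quiet times}

Let $\varpi(r)=\log(1/r)^{-1/16}$, and let $m\ge1$ be a constant depending only on $K$, fixed in the next proof. For $r_0<\min(\delta,1/e)$, we call a time $t\ge r_0$ \emph{$r_0$-quiet} if, for all $r\le r_0$,
\begin{equation}\label{eq:quiet}
A([t-r,t])\le\varpi(r)r,\qquad \sup_{t-r\le s\le t}|B_s-B_t|\le\varpi(r)\sqrt r,\qquad \rho_{t-r}\big(e^{-x/\sqrt r}\big)\ge r^m .
\end{equation}
The first condition implies $Q_t=0$. Conversely, most zeros of $Q$ are quiet.

\begin{lem}\label{lem:quiet}
As $r_0\to0$, $\ \int_0^{t_*}\PP(Q_t=0,\ t\text{ is not $r_0$-quiet})\,dt\to0$.
\end{lem}

\begin{proof}
We show that the first two conditions hold for all $r\le r_1$, outside a set whose $dt\otimes\PP$ measure tends to zero with $r_1$. We then choose $r_0\le r_1$ to get the third.

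{\it Step 1.} Define $\chi=\log(1/S)^{1/4}$ on each excursion of length $S\le\sqrt{r_1}$, and $\chi=0$ elsewhere. By Proposition \ref{prop:upper} and an integration by parts, $\E\int_0^{t_*}\chi\,dt\le C\log(1/r_1)^{-3/4}$. We discard the times $t$ at which the Hardy--Littlewood maximal function of $\chi\un_{[0,t_*]}$ exceeds $1/4$. We also discard those which follow by at most $r_1$ the end of an excursion longer than $\sqrt{r_1}$. By the weak maximal inequality, the discarded set has small measure.

Let $t$ be a remaining zero of $Q$, and let $r\le r_1$. An excursion meeting $[t-r,t]$ ends before $t$ and has length at most $\sqrt{r_1}$. Its length is in fact at most $r$, since otherwise $\chi\ge1$ on half of $[t-2r,t]$. By \eqref{eq:alpha} it follows that
\begin{equation}\label{eq:smallA}
A([t-r,t])\le r\log(1/r)^{-1/4}.
\end{equation}

{\it Step 2.} Fix $t$ and let $r=e^{-j}$, $j\in\mathbb N$. By the exponential martingale inequality, the probability that \eqref{eq:smallA} holds and that $\sup_{t-r\le s\le t}|B_s-B_{t-r}|>j^{-1/12}\sqrt r$ is at most $2\exp(-j^{1/12}/2a)$. This is summable in $j$, which gives the second condition.

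{\it Step 3.} Fix $r_1$ and discard the times $t<2r_1$. As $\langle B\rangle$ is $a$-Lipschitz, we may prescribe a modulus of continuity and a bound for $B$ on $[0,t_*]$, at the cost of a small probability. We use the barrier of Lemma \ref{lem:tube} twice.

First take a thin tube of constant width which stays above the threshold $-B_s$. It goes from a fixed point $x_0>0$ of the support of $\nu_0$, at time $0$, to the point $-B_t+2\sqrt{r_1}$, at time $t-r_1$. Its width and slope can be bounded in terms of $x_0$, $r_1$ and the prescribed bounds on $B$. So the weighted mass at its end is at least a deterministic constant $c_2>0$.

Then take the tube with centre $-B_t+2\sqrt{t-s}$ and half-width $\sqrt{t-s}$, for $t-r_1\le s\le t-r$. It stays above the threshold by Step 2, and $D\le3/2+K$ in Lemma \ref{lem:tube}. We get $\rho_{t-r}([0,4\sqrt r])\ge c_2(r/r_1)^{m-1}$, with $m$ depending only on $K$. The third condition follows for $r_0$ small.
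\end{proof}

Near a quiet time, the density is linear and the flux is constant. The following pathwise statement is proved in the Appendix.

\begin{lem}\label{lem:profile}
Fix $r_0$ and put $Z(r)=\rho_{t-r}(q_r)$. The following holds as $r\to0$, uniformly over all paths and all $r_0$-quiet times $t$. We have $Z(r)\ge r^m$. Moreover, for each continuous $h$ with $|h(y)|\le Ce^{-y}$, and uniformly in $s\in[t-r,t]$,
\[
\frac{\rho_s\big(h(\cdot/\sqrt r)\big)}{rZ(r)}\longrightarrow2\int_0^\infty yh(y)\,dy,\qquad
\frac{A([s,t])}{rZ(r)}-\frac{t-s}r\longrightarrow0 .
\]
\end{lem}

\subsection{The diffusion across scales}

Let $p_t(r)=A([t-r,t])/r$. Let $\Gamma$ have density $xe^{-x}$ on $(0,\infty)$, and put $\Xi=\pi/(a\Gamma)$. Note that $\E\,\Xi=\pi/a$.

\begin{prop}\label{prop:bessel}
For each continuous function $F$ on $[0,\infty]$ and each $h>0$, as $k\to\infty$,
\[
\int_h^{t_*}\E\Big|\E\Big[\un_{\{Q_t=0\}}\big(F(kp_t(e^{-k}))-\E F(\Xi)\big)\Bigm|\F_{t-h}\Big]\Big|\,dt\longrightarrow0 .
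\]
\end{prop}

\begin{proof}
By the Stone--Weierstrass theorem we may take $F(x)=e^{-\lambda/x}$, with $\lambda>0$. Put $\gamma=2a/\pi$, so that $\E F(\Xi)=(1+\lambda\gamma/2)^{-2}$. Fix $t$ and write $Z_j=Z(e^{-j})$ for real $j$.

{\it Step 1. The characteristics of $Z$.} The function $q=q_{t-s}(x)$ solves the backward heat equation and vanishes at $x=0$. By \eqref{eq:spde},
\[
d\rho_s(q)=\rho_s(q')\,dB_s+\tfrac a2\rho_s(q'')\,dA_s+(1-\alpha_s)\rho_s(bq')\,ds+q(1)\,dR_s .
\]
Elementary integrations give
\[
2\int_0^\infty xq_v\,dx=1,\qquad 2\int_0^\infty xq_v'\,dx=-\sqrt{2/(\pi v)},\qquad \int_0^\infty xq_v''\,dx=0 .
\]
Suppose that $t$ is $r_0$-quiet. Lemma \ref{lem:profile} then shows that on $[j,j+1]$, uniformly as $j\to\infty$:
\begin{itemize}
\item the process $Z$ equals $(1+o(1))Z_j$;
\item the bracket of its martingale part increases by
\[
a\int\rho_s(q')^2\,dA_s=(1+o(1))\,\frac{2a}\pi Z_j^2\int\frac{dA_s}{t-s}=(\gamma+o(1))Z_j^3 ;
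\]
\item its finite variation part has total variation $o(Z_j^2)+O(e^{-j/2}Z_j)$.
\end{itemize}
In the last point, the first term comes from $q''$. The second comes from the drift and from the restarts.

{\it Step 2. A bounded almost-martingale.} For $j\le k$, let
\[
f(j,z)=D_j^{-2}\exp\Big(-\frac\lambda{kD_jz}\Big),\qquad D_j=1+\frac{\lambda\gamma(k-j)}{2k} .
\]
This function takes values in $[0,1]$, is smooth up to $z=0$, and solves $\partial_jf+\frac\gamma2z^3\partial_z^2f=0$. We have $|z\partial_zf|\le1$. The functions $z^2\partial_zf$ and $z^3\partial^2_zf$ are $O(1/k)$. They vary by $o(1/k)$ when $j$ changes by at most one and $z$ by a factor $1+o(1)$.

By It\^o's formula, $f(j,Z_j)-f(j_0,Z_{j_0})=M_j+V_j$, where $M$ is a continuous local martingale and $V$ has finite variation. If $t$ is $r_0$-quiet, Step 1 shows that $V$ changes by $o(1/k)+O(e^{-j/2})$ over a unit interval. Over a part of one it changes by $O(1/k+e^{-j/2})$. Hence, given $\eta\in(0,1)$, we have $|V|\le\eta$ on $[j_0,k]$ provided that $j_0$, and then $k$, are large enough.

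{\it Step 3.} Stop $M$ when $|V|$ first exceeds $\eta$. The stopped martingale is bounded by $2$. Take $e^{-j_0}\le h$ and $G\in\F_{t-h}$. The stopped martingale has zero integral over $G\cap\{Q_{t-e^{-j_0}}=0\}$. Writing $\Omega_t$ for the event that $t$ is $r_0$-quiet, we get
\[
\Big|\E\Big[\un_{G\cap\Omega_t}\big(f(k,Z_k)-f(j_0,Z_{j_0})\big)\Big]\Big|\le\eta+2\,\PP\big(\Omega_t\,\triangle\,\{Q_{t-e^{-j_0}}=0\}\big).
\]
By Lemma \ref{lem:quiet} and \eqref{eq:sum}, the integral in $t$ of the last probability is small when $r_0$ is small and $j_0$ is large.

On $\Omega_t$ we have $Z_{j_0}\ge e^{-mj_0}$, so $f(j_0,Z_{j_0})\to\E F(\Xi)$ uniformly as $k\to\infty$. Also $f(k,Z_k)=F(kZ_k)$, and $p_t(e^{-k})/Z_k\to1$ by Lemma \ref{lem:profile}. These bounds are uniform in $G$. Taking for $G$ the events on which the conditional expectation in the statement is positive, respectively negative, concludes the proof.
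\end{proof}

\subsection{Proof of Theorem \ref{thm:jumps}}

Let $k=\log(1/\eps)$. We shall prove that, in probability as $\eps\to0$,
\begin{equation}\label{eq:LLN}
\sup_{t\le t_*}\Big|kA^\eps([0,t])-\frac\pi a\theta_t\Big|+\sup_{t\le t_*}\Big|kA_\eps([0,t])-\frac\pi a\theta_t\Big|\longrightarrow0 .
\end{equation}
Fix $J=[t_0,t_0+\ell]\subset[0,t_*]$ with $\ell\le1$.

{\it Step 1. Upper bound on the conditional mean.} Let $\eta\in(0,1)$, $r=\eps^{1-\eta}$ and $Y_t=kA^\eps([t-r,t])/r$. Then $kA^\eps(J)\le\int_JY_t\,dt+kr$, and $\E Y_t^2\le C/\eta^2$ by Proposition \ref{prop:upper}. If $Q$ has no zero in $[t-r,t]$, then $Y_t=0$. So for every $M>0$,
\[
Y_t\le\un_{\{Q_t=0\}}\big(M\wedge kp_t(r)\big)+\frac{Y_t^2}M+Y_t\un_{\{Q_t>0,\ Q\text{ has a zero in }[t-r,t]\}} .
\]
The integral of the last term tends to zero in $L^1$, by \eqref{eq:sum} and the Cauchy--Schwarz inequality. To the first term we apply Proposition \ref{prop:bessel} with $F(x)=M\wedge\frac x{1-\eta}$, for $t\ge t_0+h$. The times $t<t_0+h$ contribute at most $Mh$. Let successively $\eps\to0$, $h\to0$, $M\to\infty$ and $\eta\to0$. In view of \eqref{eq:alpha}, the positive part of
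\[
\E\big[kA^\eps(J)-\tfrac\pi a\theta(J)\mid\F_{t_0}\big]
\]
tends to zero in $L^1$.

{\it Step 2. Lower bound on the conditional mean.} Let $t$ be $r_0$-quiet and $\eps$ small. By the first condition in \eqref{eq:quiet}, no interval of length at least $\eps$ on which $\theta$ is constant meets $[t-\eps,t)$. Hence $A_\eps([t-\eps,t])=\eps p_t(\eps)$, and
\[
kA_\eps(J)\ge\int_{t_0+\eps}^{t_0+\ell}\un_{\{t\text{ is $r_0$-quiet}\}}\big(M\wedge kp_t(\eps)\big)\,dt .
\]
By Lemma \ref{lem:quiet} and Proposition \ref{prop:bessel}, the negative part of $\E[kA_\eps(J)-\frac\pi a\theta(J)\mid\F_{t_0}]$ tends to zero in $L^1$. Since $A_\eps\le A^\eps$, both conditional expectations tend to zero in $L^1$.

{\it Step 3. Law of large numbers.} Cut $[0,t]$ into intervals $J_i=[t_i,t_{i+1}]$ of length $\ell$, and put $U_i=kA^\eps(J_i)-\frac\pi a\theta(J_i)$. For small $\eps$, the variable $U_i$ is $\F_{t_{i+2}}$-measurable, and $\E U_i^2\le C\ell^2$ by Proposition \ref{prop:upper}. Treating even and odd indices separately, we see that $\sum_i(U_i-\E[U_i\mid\F_{t_i}])$ has second moment at most $C\ell$. Letting $\eps\to0$ and then $\ell\to0$ gives $\sum_iU_i\to0$ in $L^1$. The same argument applies to $A_\eps$. As both measures are positive and $\theta$ is $1$-Lipschitz, \eqref{eq:LLN} follows.

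{\it Step 4.} The jumps of $\kappa^2\mathcal N$ are the lengths of the maximal intervals on which $\theta$ is constant. Since $A_\eps\to0$, the process $\mathcal N$ has no continuous part. The sum of its jumps smaller than $\eps$ up to time $T$ is thus $\kappa^{-2}A_{\kappa^2\eps}([0,t])$, where $t=\sup\{s:\theta_s\le T\}$. Choose $t_*$ such that $\theta_{t_*}>T$ for all solutions. The stated limit follows from \eqref{eq:LLN}, because $a\kappa^2=\xi^2$. Applying it to all rational $T$ shows that every interval contains jumps. \qed

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:zipf}}

Fix $\eps$, put $\eps'=\kappa^2\eps$, and let $t_*$ be as above. Take a subsequence which realizes the upper limit in the theorem. By Theorem \ref{thm:limit} we may assume that it converges almost surely to a solution. Then $L^N\to A$, $Q^N\to Q$ and $\theta^N\to\theta$ locally uniformly.

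The avalanches of the network are the excursions of $Q^N$. As $L^N-A^N\to0$, an avalanche of size $n$ lasts $\kappa^2n/N+o(1)$, uniformly over the avalanches before $t_*$. This has two consequences.

First, each excursion of $Q$ longer than $2\eps'$ is covered, up to a set of vanishing length, by an avalanche of size larger than $\eps N$. Second, there are only boundedly many avalanches of size larger than $\eps N$. Any limit of them is an interval of length at least $\eps'$ on which $\theta$ is constant. Therefore, if $t^N$ is the last stretched time at which $\theta^N=T$,
\[
A_{\eps'}([0,t^N])-o(1)\le\kappa^2\mathcal S_N(\eps,T)\le A^{2\eps'}([0,t^N])+o(1).
\]
Moreover $\theta_{t^N}\to T$. The theorem follows from \eqref{eq:LLN}, since that convergence is uniform over all solutions.

For the corollary, the theorem shows that $\mathcal S_N(\eps,T)/\mathcal S_N(\eps^{\eta/2},T)$ tends to $\eta/2$, which gives the first assertion. It also shows that the avalanches with sizes between $\eps N$ and $\eps^{1-\eta/2}N$ contain at least $c\eta TN/\log(1/\eps)$ spikes. So there are more than $\eps^{-1+\eta}$ of them. The upper bound holds because each neuron spikes at most $1+T/\delta$ times. \qed

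\section{Appendix}

\subsection{A barrier}

\begin{lem}\label{lem:tube}
Let $y_s$ and $\ell_s>0$ be $C^1$ on $[s_0,s_1]$, with $y_s-\ell_s\ge-B_s$. Put $\psi(y)=(1-y^2)_+^3$, $g(s,y)=\psi((y-y_s)/\ell_s)$ and $D=\sup_s\ell_s(|\dot y_s|+|\dot\ell_s|+K)$. Then, for an absolute constant $C$,
\[
\tilde\rho_{s_1}(g)\ge\tilde\rho_{s_0}(g)\exp\Big(-C(1+D)^2\int_{s_0}^{s_1}\ell_s^{-2}\,ds\Big).
\]
\end{lem}

\begin{proof}
With $p=(1-y^2)_+$, we have
\[
\tfrac12\psi''-D|\psi'|\ge12p-(15+6D)p^2\ge-\tfrac1{48}(15+6D)^2\psi .
\]
In \eqref{eq:pde}, the term in $\Lambda$ vanishes and the term in $R$ is nonnegative. Gr\"onwall's lemma concludes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:profile}}

Put $\omega(r)=\rho_{t-r}(e^{-x/\sqrt r})$, so that $r^m\le\omega(r)\le\kappa^2$ for $r\le r_0$.

{\it Step 1. A forward bound.} Apply \eqref{eq:pde} on $[t-r,t]$ to
\[
g(s,y)=\exp\big(-(y+B_t)/\sqrt r-(1+K)(s-t)/r\big),
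\]
which is bounded on the support of $\tilde\rho_s$. The $dt$ term is nonpositive. The term in $R$ is $O(e^{-1/\sqrt r})$, hence $O(\omega(r))$. Using the bound on $B$ in \eqref{eq:quiet}, we get
\begin{equation}\label{eq:forward}
\sup_{t-r\le s\le t}\rho_s\big(e^{-x/\sqrt r}\big)+\Lambda([t-r,t])\le C\omega(r).
\end{equation}

{\it Step 2. Blow-up along records.} We consider the scales $r=e^{-j}\le r_0$, $j\in\mathbb N$. Call such a scale a \emph{record} if $r^{-m-1}\omega(r)$ is at least as large as at all larger scales.

Take any sequence of paths, of $r_0$-quiet times $t$ and of records $r=r_n\to0$. For $v\le0$, let $\rho^n_v$ be the image of $\rho_{t+rv}/\omega(r)$ under $x\mapsto x/\sqrt r$. Let $\Lambda^n$ be the image of $\Lambda/\omega(r)$ under $s\mapsto(s-t)/r$. By \eqref{eq:forward} and the record property, for each $V=e^i$ and all large $n$,
\begin{equation}\label{eq:growth}
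\sup_{-V\le v\le0}\rho^n_v\big(e^{-y/\sqrt V}\big)+\Lambda^n([-V,0])\le CV^{m+1}.
\end{equation}
In the rescaled form of \eqref{eq:pde}, the motion of the threshold tends to zero by \eqref{eq:quiet}. The drift is $O(\sqrt r)$. The restarts contribute $O(e^{-c/\sqrt r}r^{-m})$ for exponentially decaying test functions. By Helly's theorem, a subsequence converges, for almost every $v$, to measures $\bar\rho_v$ on $[0,\infty)$ and $\bar\Lambda$ on $(-\infty,0]$. They satisfy \eqref{eq:growth} and
\begin{equation}\label{eq:ancient}
d\bar\rho_v(g)=\bar\rho_v(\partial_vg+\tfrac12g'')\,dv-g(v,0)\,d\bar\Lambda_v .
\end{equation}

Test \eqref{eq:ancient} with odd solutions of the backward heat equation. This shows that on $(0,\infty)$ the measure $\bar\rho_v$ has density $\int P_{V+v}(x,y)\,\bar\rho_{-V}(dx)$, for almost every $V>-v$, where
\[
P_s(x,y)=2y\,q_s(x)\,e^{-y^2/2s}\,\frac{\sinh(xy/s)}{xy/s}
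\]
is the Dirichlet heat kernel. Let $V\to\infty$ with $y$ and $v$ bounded. The region $x>V^{3/4}$ contributes $o(1)$, by \eqref{eq:growth} and the Gaussian decay. In the region $x\le V^{3/4}$, we have $P_{V+v}(x,y)=(1+o(1))\,2y\,q_V(x)$ uniformly. Hence $\bar\rho_v(dy)=2\zeta y\,dy$ on $(0,\infty)$, with a constant $\zeta$.

Now test \eqref{eq:ancient} with $g(y)$ such that $g(0)=0$ and $g''(0)=1$. This gives $\bar\rho_v(\{0\})=0$ for almost every $v$. A test function with $g(0)=1$ then gives $\bar\Lambda(dv)=\zeta\,dv$. There is no atom at $v=0$, since it would make the limit of $\rho^n_0$ negative at the origin.

So $\Lambda^n$ converges locally uniformly. By the equation, the same is true of $\rho^n_v(h)$ for smooth $h$ with compact support, and by \eqref{eq:growth} for every continuous $h=O(e^{-y})$. The normalization $\rho^n_{-1}(e^{-y})=1$ forces $\zeta=1/2$. In particular, uniformly along records $r\to0$,
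\[
\frac{rZ(r)}{\omega(r)}\longrightarrow\frac12,\qquad \frac{\omega(r/e)}{\omega(r)}\longrightarrow\frac1e .
\]

{\it Step 3. All small scales are records.} Since $1/e>e^{-m-1}$, there is a uniform $r_2>0$ such that, if $r\le r_2$ is a record, then so is $r/e$. Next,
\[
r^{-1}\le r^{-m-1}\omega(r)\le\kappa^2r^{-m-1}.
\]
If $r_2$ is small, there is therefore a record between $r_2^{m+2}$ and $r_2$. So all scales below $r_2^{m+2}$ are records, and Step 2 applies to them. As the convergence there is locally uniform in $v$, it extends to all real $r\to0$. This proves the claims on $Z$ and $\rho$, and the last claim with $\Lambda$ in place of $A$.

{\it Step 4. The queue.} By the first condition in \eqref{eq:quiet}, every excursion meeting $[t-r,t]$ has length $o(r)$. The value $Q_s$ is at most the increment of $\Lambda$ since the beginning of the current excursion. It is thus $o(rZ(r))$, uniformly in $s\in[t-r,t]$. Since $A=\Lambda-Q$, the proof is complete. \qed

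\begin{thebibliography}{99}\small

\bibitem[Bak et al.(1987)]{BTW} Bak, P., Tang, C. and Wiesenfeld, K. (1987). Self-organized criticality: an explanation of the $1/f$ noise. \emph{Phys. Rev. Lett.} 59, 381--384.

\bibitem[Bally and L\"ocherbach(2026)]{BL} Bally, V. and L\"ocherbach, E. (2026). Emergence of common noise: quantitative conditional propagation of chaos. arXiv:2606.23433.

\bibitem[Beggs and Plenz(2003)]{BP} Beggs, J. M. and Plenz, D. (2003). Neuronal avalanches in neocortical circuits. \emph{J. Neurosci.} 23, 11167--11177.

\bibitem[Benayoun et al.(2010)]{Ben} Benayoun, M., Cowan, J. D., van Drongelen, W. and Wallace, E. (2010). Avalanches in a stochastic model of spiking neurons. \emph{PLoS Comput. Biol.} 6, e1000846.

\bibitem[C\'aceres et al.(2011)]{CCP} C\'aceres, M. J., Carrillo, J. A. and Perthame, B. (2011). Analysis of nonlinear noisy integrate \& fire neuron models: blow-up and steady states. \emph{J. Math. Neurosci.} 1, 7.

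\bibitem[Delarue et al.(2015a)]{DIRTa} Delarue, F., Inglis, J., Rubenthaler, S. and Tanr\'e, E. (2015a). Global solvability of a networked integrate-and-fire model of McKean--Vlasov type. \emph{Ann. Appl. Probab.} 25, 2096--2133.

\bibitem[Delarue et al.(2015b)]{DIRTb} Delarue, F., Inglis, J., Rubenthaler, S. and Tanr\'e, E. (2015b). Particle systems with a singular mean-field self-excitation. Application to neuronal networks. \emph{Stochastic Process. Appl.} 125, 2451--2492.

\bibitem[Dou and Zhou(2022)]{DZ} Dou, X. and Zhou, Z. (2022). Dilating blow-up time: a generalized solution of the NNLIF neuron model and its global well-posedness. Preprint.

\bibitem[Dunlap and Gu(2022)]{DG} Dunlap, A. and Gu, Y. (2022). A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} 50, 1204--1253.

\bibitem[Erny et al.(2021)]{ELL21} Erny, X., L\"ocherbach, E. and Loukianova, D. (2021). Conditional propagation of chaos for mean field systems of interacting neurons. \emph{Electron. J. Probab.} 26.

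\bibitem[Erny et al.(2022)]{ELL22} Erny, X., L\"ocherbach, E. and Loukianova, D. (2022). White-noise driven conditional McKean--Vlasov limits for systems of particles with simultaneous and random jumps. \emph{Probab. Theory Related Fields} 183, 1027--1073.

\bibitem[Erny et al.(2023)]{ELL23} Erny, X., L\"ocherbach, E. and Loukianova, D. (2023). Strong error bounds for the convergence to its mean field limit for systems of interacting neurons in a diffusive scaling. \emph{Ann. Appl. Probab.} 33. arXiv:2111.05213.

\bibitem[Hambly et al.(2026)]{HPRS} Hambly, B., Petronilia, A., Reisinger, C. and S{\o}jmark, A. (2026). A stochastic Fokker--Planck equation for the mean-field limit of a population of noisy integrate-and-fire neurons. arXiv:2607.11685.

\bibitem[Jones(1990)]{Jones} Jones, P. W. (1990). Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.} 102, 1--15.

\bibitem[Kaufman and Wu(1980)]{KW} Kaufman, R. and Wu, J.-M. (1980). Singularity of parabolic measures. \emph{Compositio Math.} 40, 243--250.

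\bibitem[Ledger and S{\o}jmark(2021)]{LS} Ledger, S. and S{\o}jmark, A. (2021). At the mercy of the common noise: blow-ups in a conditional McKean--Vlasov problem. \emph{Electron. J. Probab.} 26.

\bibitem[Levina et al.(2007)]{LHG} Levina, A., Herrmann, J. M. and Geisel, T. (2007). Dynamical synapses causing self-organized criticality in neural networks. \emph{Nature Phys.} 3, 857--860.

\bibitem[Taillefumier and Magnasco(2013)]{TM} Taillefumier, T. and Magnasco, M. O. (2013). A phase transition in the first passage of a Brownian process through a fluctuating boundary with implications for neural coding. \emph{Proc. Natl. Acad. Sci. USA} 110, E1438--E1443.

\bibitem[Taillefumier and Whitman(2022)]{TW} Taillefumier, T. and Whitman, P. (2022). Characterization of blowups via time change in a mean-field neural network. Preprint.

\bibitem[van Vreeswijk and Sompolinsky(1996)]{vVS} van Vreeswijk, C. and Sompolinsky, H. (1996). Chaos in neuronal networks with balanced excitatory and inhibitory activity. \emph{Science} 274, 1724--1726.

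\end{thebibliography}

\end{document}
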